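\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathcal R}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ca}{\mathrm{cap}}
\newcommand{\cu}{\mathrm{cup}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Tilting modules and the order of Burnside groups of exponent four}
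\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free Burnside group of exponent four on $m$ generators satisfies $\log_2|B(m,4)|\sim\frac{\sqrt2}{8}(4+2\sqrt2)^m$. More precisely, each multihomogeneous piece of its Lie algebra has dimension half a Pell number, up to a polynomial error. We view the three-dimensional simple Lie algebra in characteristic $2$ as a tilting module for $SL_2$, and we use a basis of its invariant forms which is adapted to the tensor ideal generated by the second Steinberg module.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B(m,4)$ be the free group of exponent $4$ on $m$ generators. Burnside \cite{Bu} asked whether such groups are finite and, if so, what their order is. Sanov \cite{Sa} proved that $B(m,4)$ is finite. Its order is known for $m\le5$, the larger cases by computer, see \cite{NO}. For general $m$ the best bounds we know of are those of Mann \cite{Ma}, see also \cite{VZ}:
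$$\tfrac12\,4^m\le\log_2|B(m,4)|\le\tfrac12\,(4+2\sqrt2)^m .$$
They leave the exponential growth rate of $\log_2|B(m,4)|$ undetermined. Our first result gives both the rate and the leading constant. Set
$$b(m)=\frac{\sqrt2}{8}\Big((4+2\sqrt2)^m-(4-2\sqrt2)^m\Big).$$

\begin{thm}\label{main}
There is a constant $C$ such that for all $m\ge1$
$$b(m)-4^m\le\log_2|B(m,4)|\le b(m)+C\,m^{100}\,4^m .$$
In particular $\log_2|B(m,4)|\sim\frac{\sqrt2}{8}(4+2\sqrt2)^m$.
\end{thm}

Secondly, we estimate the individual pieces of the Lie algebra. Let $\gamma_j$ be the lower central series of $B(m,4)$ and set $L=\bigoplus_j(\gamma_j/\gamma_{j+1})\otimes\F_2$. For $\mu\in\mathbb Z_{\ge0}^m$ let $L_\mu$ be the span of the commutators in which the $i$-th generator occurs $\mu_i$ times. Write $|\mu|=\sum\mu_i$, and let $n(\mu)$ be the number of $i$ with $\mu_i\in\{1,2\}$. The Pell numbers are
$$P_n=\frac{(1+\sqrt2)^n-(1-\sqrt2)^n}{2\sqrt2}.$$

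\begin{thm}\label{weights}
There is a constant $C$ such that for all $m$ and all non-zero $\mu\in\{0,1,2,3\}^m$
$$\tfrac12P_{n(\mu)}-1\le\dim L_\mu\le\tfrac12P_{n(\mu)}+C\,|\mu|^{100}.$$
\end{thm}

The exponent $100$ is far from optimal, and we do not obtain an exact formula for the order.

Both bounds come from the three-dimensional simple Lie algebra $X$ over $\F_2$. It is a tilting module for $SL_2$, so it has an image in the Verlinde category $\Ver_4$ of \cite{BEO} and \cite{Co}. We show that the invariant forms on $X$ which vanish in $\Ver_4$ are exactly the consequences of one identity, and that this identity holds in the Lie algebra of every group of exponent $4$. The lower bound follows by building a group from the image of $X$. For the upper bound we show in addition that the identities of $X$ of degree at most five imply all its multilinear identities, up to a space of polynomial dimension.

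Several ideas are taken from earlier work. Razmyslov \cite{Ra1} proved that groups of exponent $4$ need not be solvable. Constructing groups of small exponent from trace identities, and realizing multiplication by traces inside a relatively free algebra, are his methods, see \cite{Ra2}. The polynomials $K_r$ below are the reductions modulo $2$ of Vaughan-Lee's multilinear identities \cite{VL}. Our bases, and the argument by weights that makes them triangular, are of the same kind as the cellular bases for tilting modules in \cite{AST} and \cite{An} and the light ladders in \cite{El}. The case $\mu=(1,\dots,1)$ of Theorem \ref{weights} overlaps with the study of groups generated by involutions, see \cite{GMW} and \cite{He}, and we claim no priority for that case. Individual lower central factors are studied in \cite{Qu}, and the finite basis problem for exponent $4$ is the subject of the recent preprint \cite{Sp}. The results we quote are the existence of $\Ver_4$, a lemma of Higman and a lemma of Wright. No computer calculation enters the proofs.

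In Section 2 we describe the invariant forms on $X$, and in Section 3 we determine their image in $\Ver_4$. Section 4 contains the lower bound. Section 5 compares $X$ with the Lie algebras that satisfy its identities of low degree. In Section 6 we prove the upper bound, and in the last section we compare with the known orders.

\section{Invariant forms on the three-dimensional simple Lie algebra}

\subsection{Basic notation}
Vector spaces are over $\F_2$ unless we say otherwise. Let $X$ have basis $v_+,h,v_-$, with
$$[h,v_\pm]=v_\pm,\qquad[v_+,v_-]=h.$$
It has an invariant symmetric form whose non-zero values on the basis are $(h,h)=(v_+,v_-)=1$. One checks on the basis that
\begin{equation}\label{triple}
[[a,b],c]=(a,c)b+(b,c)a,
\end{equation}
and that $\eps(a,b,c)=([a,b],c)$ is the determinant. We give $v_\pm$ weight $\pm1$ and $h$ weight $0$.

A product of elements of a Lie algebra will mean the composite of their adjoint operators. Thus $ab\,z=(a,b)z+(a,z)b$ in $X$. It follows that
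\begin{equation}\label{traces}
\tr a=\tr ab=0,\qquad\tr abc=\eps(a,b,c),
\end{equation}
\begin{equation}\label{shuffle}
abc+acb+cab=(a,b)\,c+\eps(a,b,c)\cdot1 .
\end{equation}
Let $\beta:X\otimes X\to X$ be the bracket and $\ca:X\otimes X\to\F_2$ the form. Let $\iota$ and $\cu$ be their adjoints, and let $\sigma$ be the flip of $X\otimes X$. Then
\begin{equation}\label{webs}
\begin{gathered}
\ca\circ\cu=1,\quad\beta\circ\cu=0,\quad\ca\circ\iota=0,\quad\beta\iota=0,\quad\sigma\iota=\iota,\\
(1\otimes\ca)(\iota\otimes1)=\beta,\qquad(1\otimes\beta)(\iota\otimes1)=\sigma+\cu\circ\ca .
\end{gathered}
\end{equation}

\subsection{Trees and forests}
Let $S$ be a finite set of \emph{letters}. A \emph{tree} on $S$ has its leaves labelled bijectively by $S$ and all other nodes trivalent. We call the trivalent nodes \emph{vertices}, and an edge between two vertices an \emph{inner edge}. Trees with two and three leaves are \emph{struts} and \emph{tripods}. A \emph{monomial} is a bracketing of distinct letters, and $(u,v)$ denotes the tree obtained by joining the monomials $u$ and $v$.

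A forest on $S$ defines a multilinear form on $X^S$. Let $\R(S)$ be the span of these forms. We write $\R_N$ when $S=\{1,\dots,N\}$, and similarly for the other spaces below. By \eqref{triple} we have, at any inner edge,
\begin{equation}\label{H}
H(ab|cd):=([a,b],[c,d])=(a,c)(b,d)+(a,d)(b,c).
\end{equation}
A product of two tripods is a Gram determinant, so it is a sum of six products of struts. Call a product of struts a \emph{matching}, and call a forest \emph{basic} if it has at most one vertex. Then $\R(S)$ is spanned by basic forests. Looking at these, we see that contracting two letters with $\cu$ preserves $\R$, and hence so does composition with $\iota$.

\subsection{A basis indexed by paths}
A \emph{path} of length $N$ is a sequence $p=(p_0,\dots,p_N)$ of non-negative integers with $p_0=p_N=0$ whose steps are \emph{up} $(+1)$, \emph{flat} $(0)$ or \emph{down} $(-1)$, with no flat step at height $0$. To a step from height $k$ to height $k'$ we attach a map $X^{\otimes k}\otimes X\to X^{\otimes k'}$. It is the identity, $1\otimes\beta$ or $1\otimes\ca$, respectively. Let $F_p\in\R_N$ be the composite.

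The $F_p$ correspond to the non-crossing partitions of $\{1,\dots,N\}$ without singletons, each block carrying a left-normed tree. For a path $q$ let $v_q\in X^{\otimes N}$ have factors $v_+,h,v_-$ according to the steps of $q$. After $i$ steps $F_p$ has turned the first $i$ factors of $v_q$ into a vector of weight $q_i$ in $X^{\otimes p_i}$. Hence
\begin{equation}\label{triangular}
F_p(v_q)=0\text{ unless }q_i\le p_i\text{ for all }i,\qquad F_p(v_p)=1 .
\end{equation}

\begin{prop}\label{basis}
The $F_p$ form a basis of $\R_N$, and all linear relations between forests follow from \eqref{H}.
\end{prop}

\begin{proof}
By \eqref{triangular} it is enough to show that the $F_p$ span the space of formal combinations of forests modulo \eqref{H}. Call a forest planar if it can be drawn in a half plane with the leaves $1,\dots,N$ in order on the boundary. From \eqref{H} we get
$$H(ab|cd)+H(ad|bc)=(a,b)(c,d)+(a,d)(b,c).$$
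So flipping an inner edge changes a planar forest by planar forests with fewer vertices. Any two planar trees with the same leaves are related by flips. By induction the $F_p$ therefore span all planar forests.

It remains to see that this span is stable under the transposition of two neighbouring leaves $a$ and $b$. If they lie in different components, use $(b,w)(a,w')=(a,w)(b,w')+H(ab|ww')$. If they lie in the same component, flips shorten the route from $a$ to $b$ until it has at most one vertex, and then the transposition acts trivially. The error terms have fewer vertices and are handled by induction.
\end{proof}

Define $\chi$ to be $1$ on basic forests and $0$ on all other forests. This respects \eqref{H}, so $\chi$ is a linear functional on $\R(S)$. Let $\J(S)$ be its kernel. The product of an element of $\J$ with a forest lies in $\J$.

\begin{lem}\label{even}
If $|S|\ge4$ then $\J(S)$ is spanned by the trees on $S$.
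\end{lem}

\begin{proof}
Trees with at least four leaves lie in $\J$. The space $\J(S)$ is spanned by the sums $F+sF$ with $F$ basic and $s$ a transposition. By \eqref{triple} such a sum is zero or a matching times a tree with four or five leaves. So it is enough to show that $(a,b)H(cd|xy)$ is a sum of trees. Again by \eqref{triple},
$$(a,b)H(cd|xy)+(c,b)H(ad|xy)=([[[a,c],b],d],[x,y]).$$
Thus modulo trees we may exchange a letter of the strut with a letter of $H$. So all $45$ forms $(a,b)H(cd|xy)$ on six letters are congruent. The three with a given strut have sum zero, and hence all of them are congruent to zero.
\end{proof}

\section{The image in the Verlinde category}

\subsection{Tilting modules for $SL_2$}
Let $k$ be an algebraic closure of $\F_2$. We identify $X\otimes k$ with the tilting module $\one\oplus V$ for $SL_2(k)$, where $h$ spans $\one$ and $v_\pm$ span the natural module $V$. The bracket and the form are equivariant. If $c$ is a cyclic permutation of the factors of $V^{\otimes3}$, then $1+c+c^2$ is the projection onto the Steinberg module $S^3V$.

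We need the following result from \cite{BEO}, see also \cite{Co}. There is an abelian rigid symmetric tensor category $\Ver_4$ over $k$, with simple unit object and exact tensor product. There is a symmetric monoidal functor from tilting modules to $\Ver_4$, and its kernel is the tensor ideal generated by $S^3V$. In particular $V\ne0$ in $\Ver_4$. We use two consequences.
\begin{enumerate}
\item A morphism that is symmetric in three arguments from $V$ vanishes in $\Ver_4$.
\item The form $V\otimes V\to\one$ is an epimorphism in $\Ver_4$. Hence so are $\beta$, $\eps$ and $(\beta,\ca):X\otimes X\to X\oplus\one$, and dually $\iota$ is a monomorphism.
\end{enumerate}
Let $\C(S)$ be the image of $\R(S)$ in $\Hom_{\Ver_4}(X^{\otimes S},\one)$, and let $\I(S)$ be the kernel of $\R(S)\to\C(S)$.

\subsection{The polynomials $K_r$}
Let $\zeta_1,\dots,\zeta_r$ be central variables of square zero and put $g=(1+\zeta_1x_1)\cdots(1+\zeta_rx_r)$. Define the non-commutative polynomial $K_r(x_1,\dots,x_r)$ over $\F_2$ as the coefficient of $\zeta_1\cdots\zeta_r$ in $(g+1)^3$. Then $K_1=K_2=0$, and $K_3$ is the sum of all six words. The coefficient of a word in $K_4$ is its number of ascents. Moreover
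\begin{equation}\label{swap}
K_r(\dots,a,b,\dots)+K_r(\dots,b,a,\dots)=K_{r-1}(\dots,[a,b],\dots).
\end{equation}
When the $x_i$ lie in $X$, the operator $g$ is orthogonal of determinant $1$. The Cayley--Hamilton theorem then gives
\begin{equation}\label{CH}
(g+1)^3=(\tr g+1)\,g\,(g+1).
\end{equation}

\begin{lem}\label{Kvanish}
For every $r$ the morphism $K_r:X^{\otimes r}\otimes X\to X$ vanishes in $\Ver_4$.
\end{lem}

\begin{proof}
By induction and \eqref{swap}, $K_r$ is symmetric in $\Ver_4$. So its components with at least three of the $x_i$ in $V$ vanish. In the other components we may put the arguments $h$ first. They contribute to $g$ a factor $t$ which fixes $h$ and acts on $V$ by a scalar $\lambda$ with $\lambda^2=1$. For $g=t(1+\zeta v)(1+\eta w)$ with $v,w\in V$ we find $\tr g+1=\zeta\eta(v,w)(1+\lambda)$. This is killed by $g+1$, so these components vanish by \eqref{CH}.
\end{proof}

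Set $\rho(x_1,\dots,x_7)=(K_5(x_1,\dots,x_5)x_6,x_7)$. By the lemma $\rho\in\I_7$.

\begin{lem}\label{rho}
We have $\rho(v_+,v_+,v_+,h,v_-,v_-,v_-)=1$.
\end{lem}

\begin{proof}
Let $U=\ad v_+$, so that $U^3=0$. The first three factors of $g$ have product $g_0=1+e_1U+e_2U^2$, where $e_1,e_2$ are the elementary symmetric functions of $\zeta_1,\zeta_2,\zeta_3$. By weights and \eqref{traces} we get $\tr g+1=e_1\zeta_4\zeta_5$. Also $g_0^2=1$, $e_1^2=0$ and $e_1e_2=\zeta_1\zeta_2\zeta_3$. So \eqref{CH} gives $K_5=U^2$, and $(U^2v_-,v_-)=1$.
\end{proof}

\subsection{Good and bad paths}
Call a path \emph{good} if its heights are at most $3$ and it has no flat step at height $3$. Otherwise call it \emph{bad}. Let $I_N$ be the number of good paths of length $N$. They are the closed walks at $0$ in the graph $0-1-2-3$ with loops at $1$ and $2$. Under the symmetry of this graph its adjacency matrix splits into $\left(\begin{smallmatrix}0&1\\1&2\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Therefore
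\begin{equation}\label{IN}
I_N=\begin{cases}\frac12P_{N-1}&\text{if $N$ is odd,}\\ \frac12(P_{N-1}+1)&\text{if $N$ is even.}\end{cases}
\end{equation}

\begin{thm}\label{Ver}
The $F_p$ with $p$ good form a basis of $\C_N$. The space $\I_N$ is spanned by the forms $F\cdot\rho(w_1,\dots,w_7)$, where $F$ is a forest and the $w_i$ are monomials.
\end{thm}

\begin{proof}
A bad path $p$ has a flat step at a height $k\ge3$, or two consecutive steps $k\to k+1\to k$ with $k\ge3$. Let $\hat\rho:X^{\otimes4}\to X^{\otimes3}$ be adjoint to $\rho$. In the definition of $F_p$ replace this step by $1\otimes\hat\rho$, respectively these two steps by $1\otimes(\hat\rho\circ(1\otimes\beta))$. Call the result $F'_p$.

The three top strands at this place belong to different components of $F_p$. Hence $F'_p$ has the form $F\cdot\rho(w_1,\dots,w_7)$ and lies in $\I_N$. Lemma \ref{rho} says that $\hat\rho(v_+^{\otimes3}\otimes h)=v_+^{\otimes3}$, so $F'_p$ also satisfies \eqref{triangular}. Thus the $F_p$ for good $p$ and the $F'_p$ for bad $p$ together form a basis of $\R_N$. It remains to prove that the former are linearly independent in $\Ver_4$.

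In $\Ver_4$ define non-zero subobjects $U_k\subset X^{\otimes k}$ by
$$U_0=\one,\quad U_1=X,\quad U_2=\im\iota,\quad U_3=\im\big((\iota\otimes1)\circ\cu\big).$$
Order the steps by down $<$ flat $<$ up. We claim that for each step $k\to k'$ allowed in a good path there is a subobject $Z\subset U_k\otimes X$ which is killed by all smaller steps and is mapped onto $U_{k'}$ by the given one. This follows from \eqref{webs}:
\begin{enumerate}
\item For $k=0$ take $Z=X$.
\item For $k=1$ take $X\otimes X$, $\ker(\ca)$ and $\im\iota$ for the steps down, flat and up.
\item For $k=2$ identify $U_2\otimes X$ with $X\otimes X$ by $\iota\otimes1$. The steps down and flat become $\beta$ and $\sigma+\cu\circ\ca$. Take $X\otimes X$, $\im\iota$ and $\im(\cu)$.
\item For $k=3$ we have $U_3\otimes X\simeq X$, and the step down is $\iota$.
\end{enumerate}
Let $p$ be good and put $Z_0=\one$. Suppose that the first $i-1$ steps of $p$ map $Z_{i-1}\subset X^{\otimes(i-1)}$ onto $U_{p_{i-1}}$. Let $Z_i\subset Z_{i-1}\otimes X$ be the preimage of the subobject $Z$ for the $i$-th step. Then the first $i$ steps map $Z_i$ onto $U_{p_i}$. So $F_p$ is non-zero on $Z_N$, whereas $F_q$ kills $Z_N$ for every good $q$ that is lexicographically smaller than $p$.
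\end{proof}

There is no bad path of length at most $6$ and exactly one of length $7$. This gives the following.

\begin{cor}\label{low}
The operators $K_3$ and $K_4$ vanish on $X$. The form $\rho$ spans $\I_7$, and hence it is symmetric in its seven letters.
\end{cor}

\section{The lower bound}

Let $\Omega=\{1,\dots,m\}\times\{1,2,3\}$ and
$$\A=\bigoplus_{S\subset\Omega}\Hom_{\Ver_4}(X^{\otimes S}\otimes X,X).$$
The product of the summands for $S$ and $S'$ is composition if $S\cap S'=\emptyset$ and zero otherwise. For $a\in\Omega$ let $x_a\in\A$ be the bracket, placed in the summand for $\{a\}$. The elements $1+x_a$ are involutions. If $g$ is any product of them, then $(g+1)^3$ is a sum of values of the $K_r$. So $g^4=1$ by Lemma \ref{Kvanish}.

We therefore get a homomorphism $B(m,4)\to\A^\times$ which sends the $i$-th generator to $(1+x_{i1})(1+x_{i2})(1+x_{i3})$. Taking leading terms gives a Lie algebra homomorphism $L\to\A$ which sends this generator to $y_i=x_{i1}+x_{i2}+x_{i3}$.

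\begin{prop}\label{lower}
For $\mu\in\{0,1,2,3\}^m$ the image of $L_\mu$ in $\A$ has dimension at least $\frac12P_{n(\mu)}-1$. The sum of these images is direct.
\end{prop}

\begin{proof}
The sum is direct because $\A$ is graded by the sizes of the sets $S\cap(\{i\}\times\{1,2,3\})$. For the first claim we may assume $n=n(\mu)\ge3$. Put
$$s_i=y_i^2=\sum_{j<l}[x_{ij},x_{il}].$$
Since $[s_i,w]=[y_i,[y_i,w]]$, every commutator of length at least two in the $y_i$ and $s_i$ lies in the image of $L$.

Take $f\in\J_{n+1}$. Name its letters $0$, $y_i$ for $\mu_i=1$, and $s_i$ for $\mu_i=2$. By Lemma \ref{even} the form $f\cdot\prod_{\mu_i=3}(y_i,s_i)$ is a sum of trees. Rooting them at $0$ we get a Lie polynomial in the $y_i$ and $s_i$. Its value in $\A$ lies in the image of $L_\mu$.

Consider the component of this value at $S=\{(i,j)\mid j\le\mu_i\}$. It is obtained from $f$ by composing with $\beta$ for each $\mu_i=2$, multiplying by $3\eps=\eps$ for each $\mu_i=3$, and applying $\ad$ at the root. All three operations are injective in $\Ver_4$, because $\beta$ and $\eps$ are epimorphisms and $\iota$ is a monomorphism. The image of $\J_{n+1}$ in $\C_{n+1}$ has dimension at least $I_{n+1}-1$, and \eqref{IN} finishes the proof.
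\end{proof}

Summing over $\mu$ one coordinate at a time, we find
\begin{equation}\label{sum}
\sum_{\mu\in\{0,1,2,3\}^m}\tfrac12P_{n(\mu)}=\frac{(2+2(1+\sqrt2))^m-(2+2(1-\sqrt2))^m}{4\sqrt2}=b(m).
\end{equation}
This proves the lower bounds in Theorems \ref{main} and \ref{weights}.

\section{Identities of low degree}

\subsection{Trees modulo short relations}
Take a linear relation between trees with at most six leaves which holds in $\R$, and substitute monomials for its letters. Let $\T(S)$ be the formal span of the trees on $S$ modulo all relations obtained in this way. Let $\varphi:\T(S)\to\R(S)$ be the natural map and $\N(S)$ its kernel.

For $4\le|S|\le6$ the map $\varphi$ is an isomorphism onto $\J(S)$. We use this to regard elements of $\J$ on at most six letters as elements of $\T$. The aim of this section is the following result.

\begin{thm}\label{kernel}
We have $\dim\N_N=O(N^{100})$.
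\end{thm}

\subsection{Multiplication by struts}
Let $t=H(cd|xy)$ be a tree with a chosen inner edge, so that $c,d,x,y$ are monomials. The form $(a,b)H(cd|xy)$ on six letters lies in $\J$ and hence in $\T$. Substituting the monomials we get an element $\{a,b\}t\in\T$. We also allow monomials in place of $a$ and $b$.

\begin{lem}\label{slide}
The element $\{a,b\}t$ does not depend on the choice of inner edge. Moreover $\{[a,b],c\}t=\{a,[b,c]\}t$.
\end{lem}

\begin{proof}
We work with seven letters. For a pair $A=\{a,b\}$ write $[A]=[a,b]$. Let $A,B$ be disjoint pairs, let $x,y,z$ be the other letters, and let $G\in\R(\{A,B,x,y,z\})$. Substituting $[B]$ for $B$ gives an element of $\J$ on six letters. Regard it as an element of $\T$ and then substitute $[A]$ for $A$. We can also do this in the opposite order. The two results agree if $G$ is a tree. By Lemma \ref{even} their sum is therefore $\chi(G)\,\partial(A,B)$, for an element $\partial(A,B)\in\T_7$ which does not depend on $G$.

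It is enough to prove that $\partial(A,B)=0$. Indeed, $G=(x,y)\eps(A,z,B)$ then shows that two adjacent inner edges give the same result. And $G=(A,z)\eps(B,x,y)$ shows that $\{[A],z\}H(B|xy)$ is symmetric in the three letters of $A\cup\{z\}$, which is the second claim.

By \eqref{traces} the element
$$\theta(a,b,c;x,y,z)=\eps(abc\,x,y,z)+\eps(x,abc\,y,z)+\eps(x,y,abc\,z)\in\T_6$$
maps to $\eps(a,b,c)\eps(x,y,z)$. So it is symmetric in each triple and under exchange of the triples. Put $g(wa;bc)=\theta([w,a],b,c;x,y,z)$. Taking $G=(A,B)\eps(x,y,z)$ gives $\partial(A,B)=g(A;B)+g(B;A)$.

We have $[w,b]c+[w,c]b+[b,c]w=K_3(w,b,c)$, and this operator is zero in $\T$ by Corollary \ref{low}. Multiplying it on the left by $a$ and inserting it in $\theta$ gives $g(wb;ac)+g(wc;ab)=g(bc;wa)$. Hence
\begin{equation}\label{star}
\partial(wa,bc)=g(wa;bc)+g(wb;ac)+g(wc;ab).
\end{equation}
The right side is symmetric in $a,b,c$. So $\partial(A,B)$ depends only on the set $A\cup B$.

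By the Jacobi identity, the sum over all six leaves of the result of bracketing that leaf with $w$ is zero on any tree. Apply this to $\theta(a,b,c;x,y,z)$ and use \eqref{star}. We find that $\partial$ takes the same value on $\{w,a,b,c\}$ and $\{w,x,y,z\}$. Any two $4$-subsets of a $7$-set are joined by a chain of such pairs, so $\partial$ is constant.

Finally fix $x$ and $y$. For disjoint pairs $A,B$ among the other five letters, with remaining letter $z$, let $e(A,B)\in\T_7$ be obtained by substituting $[A]$ in $(x,y)H(Az|B)\in\T_6$. Then $e(A,B)+e(B,A)=\partial$. For fixed $A$ the sum of $e(A,B)$ over the three choices of $B$ is zero, by the Jacobi identity. There are $15$ unordered choices of $\{A,B\}$, so summing over all $A$ gives $15\,\partial=0$.
\end{proof}

Write $t(y)$ for a tree with at least four leaves, one of which is $y$. This leaf hangs at an end of an inner edge. So \eqref{triple}, read on six letters, gives
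\begin{equation}\label{X}
t([[w,y],d])=\{w,d\}\,t(y)+\{y,d\}\,t(w)\quad\text{in }\T .
\end{equation}

\begin{lem}\label{action}
On the spaces $\T(S)$ with $|S|\ge13$ the operators $\{a,b\}$ extend to an action of $\R$, for which $\varphi$ is linear. If $t$ and $t'$ are trees on disjoint sets of at least $13$ letters, then $\varphi(t)\,t'=\varphi(t')\,t$.
\end{lem}

\begin{proof}
In a defining relation of $\T(S)$, one of the at most six substituted monomials has at least three letters. Compute $\{a,b\}$ at an inner edge inside that monomial. The result is a sum of defining relations, so $\{a,b\}$ is well defined on $\T(S)$.

A tree on $S$ can be written as $(u,v)$ where $u$ and $v$ both have at least three letters. Computing one operator inside $u$ and the other inside $v$ shows that the operators commute.

Let a tree $(u,v)$ act by $\{u,v\}$. By Lemma \ref{slide} this does not depend on the edge at which the tree is cut. So forests act, and by Proposition \ref{basis} we only have to check \eqref{H}. Put $w=[[a,b],c]$. Repeated use of \eqref{X} gives
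\begin{align*}
\{w,d\}t(y)&=t([[w,y],d])+\{y,d\}t(w)\\
&=\{a,c\}\big(t([[b,y],d])+\{y,d\}t(b)\big)+\{b,c\}\big(t([[a,y],d])+\{y,d\}t(a)\big)\\
&=\big(\{a,c\}\{b,d\}+\{b,c\}\{a,d\}\big)t(y),
\end{align*}
as required.

For the last claim write $t=(y,z)$ and $t'=(w,d)$, where $y$ and $d$ are letters. By \eqref{X} both $\{w,d\}t$ and $\{y,z\}t'$ equal $H(wy|dz)+\{y,d\}(w,z)$.
\end{proof}

\subsection{The size of the kernel}

\begin{lem}\label{present}
The linear relations between basic forests in $\R(S)$ are spanned by the products of a matching and a relation on at most $39$ letters.
\end{lem}

\begin{proof}
We reduce forests to sums of basic forests by two kinds of moves: \eqref{H} at an inner edge, and the Gram formula for two tripods. Each move removes two vertices, and moves at disjoint pairs of vertices commute. By Proposition \ref{basis} it is enough to show that all complete reductions of a forest $F$ agree modulo the stated products. We use induction on the number of vertices.

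If $F$ has at most $13$ vertices, then its components other than struts have at most $39$ leaves in all, and we are done. Otherwise consider two possible first moves. They involve at most $4$ vertices, which have at most $8$ further neighbouring vertices. So at least two vertices remain. Either one of these lies on an inner edge, or both are tripods. In both cases there is a third move disjoint from the two given ones. It commutes with each of them, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
Let $|S|>100$. Let $\N_0\subset\T(S)$ be spanned by the elements $M\kappa$, where $\kappa\in\N(S_0)$, $13\le|S_0|\le100$, and $M$ is a matching on $S\setminus S_0$. We first prove that $\N(S)=\N_0$.

For such $S_0$ and $M$ and for $f\in\J(S_0)$, put $[f,M]=M\varphi^{-1}(f)\in\T(S)/\N_0$. This is well defined, and it is unchanged when struts are moved from $M$ into $f$. By moving struts we define $[f,M]$ also for $|S_0|<13$.

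Consider the graph whose nodes are the basic forests on $S$, with an edge from $F$ to $sF$ for each transposition $s$. Write $F=F_0M$, where $F_0$ consists of the tripod, if there is one, and the components met by $s$. Give this edge the value $[F_0+sF_0,M]$.

The symmetric group has a presentation by its transpositions in which each relation involves at most four letters. The stabilizer of a basic forest is generated by permutations of at most four letters. So the cycles of our graph are generated by closed walks during which all but $11$ letters stay in a fixed matching $M$. The values along such a walk add up to $[0,M]=0$. The graph is connected. Hence we get a linear map $\psi$ from formal sums of an even number of basic forests to $\T(S)/\N_0$, with $\psi(fM)=[f,M]$ whenever $f$ involves at most $100$ letters. By Lemma \ref{present}, $\psi$ factors through $\J(S)$.

By the Jacobi identity $\T(S)$ is spanned by trees which contain $[[w,y],d]$ for three letters $w,y,d$. So \eqref{X} and induction show that $\T(S)$ is spanned by the elements $Mt$, where $t$ has $13$ or $14$ leaves. On these $\psi\varphi$ is the natural projection. Therefore $\N(S)=\N_0$.

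Now let $\kappa\in\N(S_0)$ and suppose $|S\setminus S_0|\ge13$. By Lemma \ref{action}, every tree $t$ on $S\setminus S_0$ satisfies $\varphi(t)\kappa=\varphi(\kappa)t=0$. By Lemma \ref{even} a sum of two matchings is a sum of such trees. So $M\kappa$ does not depend on $M$, and for large $N$
$$\dim\N_N\le\sum_{j=13}^{100}\binom Nj\dim\N_j.\qedhere$$
\end{proof}

\section{The upper bound}

\subsection{Identities in groups of exponent four}
The first two lemmas are well known, cf.\ \cite{VL} and \cite{Wr}. We include proofs of the exact forms we need.

\begin{lem}\label{squares}
In a group of exponent $4$ we have $\gamma_j^2\subset\gamma_{j+2}$ for $j\ge2$.
\end{lem}

\begin{proof}
In $\langle a,b\rangle$ the collection formula gives
$$1=(ab)^4\equiv[b,a]^6[b,a,a]^4[b,a,b]^{14}\pmod{\gamma_4}.$$
Reading this modulo $\gamma_3$ shows that $\gamma_j/\gamma_{j+1}$ has exponent $2$ for $j\ge2$. The formula then gives $[b,a]^2\in\gamma_4(\langle a,b\rangle)$. Apply this with $a\in\gamma_{j-1}$, and note that $\gamma_j/\gamma_{j+2}$ is abelian.
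\end{proof}

In particular
\begin{equation}\label{order}
\log_2|B(m,4)|=m+\dim L .
\end{equation}

\begin{lem}\label{identities}
In $L$ the following hold.
\begin{enumerate}
\item $K_r(x_1,\dots,x_r)z=0$ for all $r$ and all $x_1,\dots,x_r,z$.
\item $(x^2c+xcx+cx^2)z=0$ if $x$ has degree $1$ and $c,z$ have degree at least $2$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Higman's lemma, see \cite{Ne}, Section 3.3. It says that if an element of the $j$-th lower central term of a free group becomes trivial when any one generator is deleted, then it is a product of commutators of length at least $j$, each involving every generator.

(1) Start with $w=(zx_1\cdots x_r)^4$ in the free group on $z,x_1,\dots,x_r$. For each generator in turn, beginning with $z$, replace $w$ by $w\,\pi(w)^{-1}$, where $\pi$ deletes that generator. The result $w'$ is a product of fourth powers, and Higman's lemma applies to it.

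Use the Magnus expansion over $\F_2$, modulo words with a repeated letter. After the first replacement we have $1+(1+g+g^2+g^3)z$, where $g=\prod(1+\ad x_i)$. The later replacements remove the terms which omit some $x_i$. Since $1+g+g^2+g^3=(g+1)^3$, the expansion of $w'$ is $1+K_r(x_1,\dots,x_r)z$. So $w'$ is a product of multilinear commutators with sum $K_rz$ modulo $2$, and of longer commutators involving every generator. Substituting elements of lower central terms of $B(m,4)$ gives (1).

(2) Construct $w'$ in the same way from $(zxc)^4$, and use the full Magnus expansion over $\F_2$. The lowest term of $w'-1$ is the part of $(z+x+c)^4$ which involves all three letters. So the basic commutators of length $3$ occur in $w'$ with even exponents. Those of length $4$ containing $x$ twice have sum $(x^2c+xcx+cx^2)z$ modulo $2$.

Now substitute $c\in\gamma_i$ and $z\in\gamma_j$ with $i,j\ge2$. The even powers of the commutators of length $3$ lie in $\gamma_{i+j+3}$ by Lemma \ref{squares}. So do the other commutators of length $4$, and all longer ones, since they involve every letter. This proves (2).
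\end{proof}

\begin{lem}\label{five}
The Lie algebra $L$ satisfies all multilinear identities of $X$ of degree at most $5$.
\end{lem}

\begin{proof}
A multilinear Lie polynomial of degree $r+1$ is a unique combination of the $r!$ words in $r$ letters, applied to the last letter. By Lemma \ref{even} the space of identities of $X$ of this degree has dimension $r!-\dim\J_{r+2}$ for $r\ge2$. Since $\dim\R_N=3,6,15$ for $N=4,5,6$, this is $0,1,10$ for $r=2,3,4$. For $r=3$ the identity is $K_3$.

For $r=4$ consider the eleven polynomials $aK_3(b,c,d)$, $K_3([a,b],c,d)$ and $K_4$. They vanish on $X$ and on $L$, so it is enough to show that they span a space of dimension $10$. The first is the sum of the words beginning with $a$. The second is the sum of the words in which $a$ and $b$ are adjacent. A linear dependence therefore reads
$$f(w_1)+e(w_1w_2)+e(w_2w_3)+e(w_3w_4)+\lambda\,\mathrm{asc}(w)=0\quad\text{for all words }w,$$
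where $e$ is symmetric and $\mathrm{asc}$ counts ascents. Adding the equation for the reversed word gives $f(w_1)+f(w_4)=\lambda$. Hence $\lambda=0$ and $f$ is constant. Comparing $w$ with $w_2w_3w_4w_1$ shows that $e$ is constant, and then $e=f$. So there is just one dependence.
\end{proof}

\subsection{Repeated letters}
Fix a non-zero $\mu\in\{0,1,2,3\}^m$. Let $S$ consist of a root $0$ and blocks $S_1,\dots,S_m$ with $|S_i|=\mu_i$, and put $N=|S|=|\mu|+1$. For two letters $a,b$ let $U_{ab}\subset\R(S)$ be spanned by the forms $(a,b)F$ and $F'([a,b],\dots)$, with $F,F'\in\R$. Let $U$ be the sum of the $U_{ab}$ over all pairs $a,b$ lying in one block.

\begin{prop}\label{blocks}
We have $\dim\R(S)/(\I(S)+U)\le I_{n(\mu)+1}+O(N^2)$.
\end{prop}

\begin{proof}
We work in $\C$ and remove the blocks of size $2$ and $3$ one at a time.

Let $a,b$ lie in one block. Composition with $\iota$ is a map $\iota^*:\C(S)\to\C(S')$, where $S'$ has a single letter $s$ in place of $a,b$. It takes a tree $(y,ab\,z)$ to $\eps(y,s,z)$. By Lemma \ref{even} its cokernel therefore has dimension at most $1$. It kills $U_{ab}$ by \eqref{webs}. Since $(\beta,\ca)$ is an epimorphism, $U_{ab}$ has dimension $I_{N-1}+I_{N-2}$ in $\C(S)$. So by \eqref{IN}
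$$\dim(\ker\iota^*/U_{ab})\le I_N-2I_{N-1}-I_{N-2}+1\le1 .$$
For a pair $c,d$ in another block, the bound on the cokernel shows that $\iota^*U_{cd}$ has codimension at most $2$ in the corresponding subspace of $\C(S')$. Thus replacing a block of size $2$ by a single letter lowers the dimension of the quotient by at most $O(N)$.

Suppose that the block is $\{a,b,c\}$. By \eqref{webs}, $\iota^*U_{bc}$ contains $F\circ(\sigma+\cu\circ\ca)$ for all $F\in\C(S')$, where the operator acts on the letters $s,c$. These forms make up the kernel of the contraction of $s$ with $c$. This contraction is surjective, and it maps each $U_{de}$ from another block onto the corresponding subspace. Thus deleting a block of size $3$ also lowers the dimension of the quotient by at most $O(N)$.

After at most $N$ steps we are left with $\C_{n(\mu)+1}$.
\end{proof}

\subsection{Proof of the main results}
We may assume $N\ge4$. Root the trees on $S$ at $0$, and substitute the $i$-th generator of $L$ for every letter of $S_i$. By Lemma \ref{five} this defines a surjection $\ev:\T(S)\to L_\mu$. Put $W=\varphi(\ker\ev)$. Then
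\begin{equation}\label{reduce}
\dim L_\mu\le\dim\N(S)+\dim\R(S)/W .
\end{equation}

\begin{lem}\label{W}
The space $W$ contains a subspace of $\I(S)+U$ of codimension $O(N^{14})$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_7$ be monomials which together use all letters of $S$. Since $\rho$ is symmetric, we may assume that $0$ occurs in $w_7$. Then $\rho(w_1,\dots,w_7)\in W$ by Lemma \ref{identities}(1) with $r=5$.

By Theorem \ref{Ver} and \eqref{triple}, $\I(S)$ is spanned by the forms $F\cdot\rho(w_1,\dots,w_7)$ with $F\in\R$ and each $w_i$ of length at most $2$. There are $O(N^{14})$ choices of the $w_i$. For each choice the condition $F\in\J$ has codimension at most $1$. If it holds and $F\ne0$, then $F\cdot(w_1,y)$ is a sum of trees $(w',y)$ by Lemma \ref{even}. So $F\cdot\rho(w_1,\dots,w_7)$ is a sum of forms $\rho(w',w_2,\dots,w_7)$ and lies in $W$.

Now let $a,b$ lie in one block. If $F'\in\J$, then $F'([a,b],\dots)\in W$, because $[x,x]=0$ in $L$. Next consider a tree $t=(w,[c,z])$ on $S\setminus\{a,b\}$, where $0$ occurs in $w$ and the monomials $c,z$ have length at least $2$. By \eqref{shuffle}
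$$\big(w,(abc+acb+cab)z\big)=(a,b)\,t+([a,b],c)(w,z).$$
The left side lies in $W$ by Lemma \ref{identities}(2). The last term is of the kind just treated. So $(a,b)t\in W$.

These trees $t$ span the second derived ideal, and the multilinear part of a free metabelian Lie algebra on at most $N$ letters has dimension at most $N$. So $W\cap U_{ab}$ has codimension $O(N)$ in $U_{ab}$. There are at most $N$ pairs $a,b$.
\end{proof}

Combining \eqref{reduce}, Theorem \ref{kernel}, Lemma \ref{W} and Proposition \ref{blocks} we get
$$\dim L_\mu\le I_{n(\mu)+1}+O(N^{100}).$$
By \eqref{IN} this completes the proof of Theorem \ref{weights}.

Finally we use Wright's lemma \cite{Wr}. It says that in a group of exponent $4$ a left-normed commutator of length $j\ge6$ with four or more equal entries lies in $\gamma_{j+1}$. So the $L_\mu$ with some $\mu_i\ge4$ contribute only $O(m^5)$ to $\dim L$. The other $4^m$ weights satisfy $|\mu|\le3m$. Now \eqref{order}, Theorem \ref{weights} and \eqref{sum} give the upper bound in Theorem \ref{main}. \qed

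Summing only over the weights with $|\mu|=j$ gives the ranks of the lower central factors.

\begin{cor}
Put $\alpha_\pm=1\pm\sqrt2$. Uniformly in $j$, the rank of $\gamma_j/\gamma_{j+1}$ differs by $O(m^{100}4^m)$ from the coefficient of $t^j$ in
$$\frac{\sqrt2}{8}\Big((1+\alpha_+t+\alpha_+t^2+t^3)^m-(1+\alpha_-t+\alpha_-t^2+t^3)^m\Big).$$
\end{cor}

\section{Small ranks}

The integers $b(m)$ satisfy $b(m+1)=8b(m)-8b(m-1)$. They compare with the known orders, see \cite{NO}, as follows.
$$\begin{array}{c|ccccc}
m&1&2&3&4&5\\ \hline
\log_2|B(m,4)|&2&12&69&422&2728\\
b(m)&1&8&56&384&2624
\end{array}$$

\begin{rem}
For $m\le5$ the difference between the two rows equals $2^{m-4}(m^2+5m+2)$. We have no proof that this persists. It does suggest that the true error in Theorem \ref{main} is much smaller than $4^m$.
\end{rem}

\end{document}
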